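\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\dist{\operatorname{dist}}
\newcommand\vol{\mathrm{vol}}
\newcommand\id{\mathrm{id}}
\newcommand\Id{\mathrm{Id}}
\newcommand\Isom{\mathrm{Isom}}
\newcommand\Det{\operatorname{Det}}
\newcommand\Div{\operatorname{div}}
\newcommand\Fl{\mathrm{Fl}}
\newcommand\cI{\mathcal I}
\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand\labelenumi{(\roman{enumi})}

\begin{document}
\begin{center}
{\Large Optimal rigidity estimates between Riemannian manifolds:\\[1mm]
boundaries and continuous metrics}\\[5mm]
Claude. Autonomous unpublished manuscript\\[6mm]
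\begin{minipage}[c]{0.85\textwidth}\small
\begin{center}{\bf Abstract}\end{center}
Let $M$ be a compact Riemannian manifold with Lipschitz boundary and let $N$ be a
closed, or more generally cocompact, manifold of the same dimension. We determine
exactly when maps $f:M\to N$ satisfy the linear rigidity estimate
$$\inf_\phi d_{1,p}(f,\phi)\le C\|\dist(df,SO)\|_{L^p},\qquad 1<p<\infty,$$
where $\phi$ ranges over the orientation preserving isometric immersions. It holds
if and only if every Killing field of $M$ is integrable. Otherwise no estimate
holds with any H\"older exponent.

We also characterize the targets for which the estimate holds for all $M$. They
include the real analytic ones and generic ones. This proves the conjectures of
Kupferman and Maor for simply connected symmetric spaces and for generic metrics.
For maps of a manifold with boundary to itself the estimate always holds.

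For closed manifolds we remove the smoothness assumption in the theorem of Conti,
Dolzmann and M\"uller. The $W^{1,p}$ estimate holds for Lipschitz metrics and, in
eigenfunction coordinates, for H\"older metrics. Its $L^p$ part holds for all
continuous metrics.
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Main results}

The model for all results in this paper is the geometric rigidity estimate of
Friesecke, James and M\"uller.

\begin{theorem}[\cite{FJM02}, Theorem 3.1]\label{th:FJM}
Let $U\subset\R^n$ be a bounded connected Lipschitz domain and $1<p<\infty$. There
is a constant $C$ such that for every $v\in W^{1,p}(U;\R^n)$ some $R\in SO(n)$
satisfies
\begin{equation}
\|Dv-R\|_{L^p(U)}\le C\|\dist(Dv,SO(n))\|_{L^p(U)}.
\end{equation}
The constant is invariant under dilations, and it is uniform over domains which are
uniformly bilipschitz images of a cube.
\end{theorem}

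For $p\ne2$ and for the uniformity see \cite{FJM06,CS06,CZ23}. The theorem was
preceded by John's estimate for small strains \cite{John61} and by Reshetnyak's
qualitative stability theorem \cite{Res67}. It is the basic tool for passing from
nonlinear elasticity to linear and to lower-dimensional theories.

Kupferman, Maor and Shachar \cite{KMS19} extended Reshetnyak's theorem to maps
between Riemannian manifolds. The linear estimate has been proved in two curved
situations. The first is that of maps into a round sphere, see \cite{KM24,LN26} and
the earlier work \cite{CLS22}. The second is the theorem of Conti, Dolzmann and
M\"uller \cite{CDM24} on maps of a smooth closed manifold to itself, which is our
starting point.

Kupferman and Maor \cite[Section 1]{KM24} conjectured that the estimate holds on
all Lipschitz subdomains of a symmetric space, and of a closed manifold with a
generic metric. They also conjectured that it holds in every closed manifold if
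isometries are replaced by isometric immersions. The last conjecture is false.
Conti, Dolzmann and M\"uller \cite{CDM26} observed that a flat disc which exactly
fills the flat part of a surface can be translated at an extremely small cost. As a
substitute for rigidity they proved an approximation theorem by uniformly $W^{2,m}$
maps. They left open under which conditions rigidity itself holds.

\medskip

We answer this question in the following setting. Let $n\ge2$. The manifold $(M,g)$
is the closure of a relatively compact connected open set $M^\circ$ with Lipschitz
boundary, possibly empty, in a smooth oriented Riemannian $n$-manifold. The target
$(N,h)$ is a smooth connected oriented Riemannian $n$-manifold without boundary. We
assume that it is \emph{cocompact}: the translates of some compact set under
$\Isom_+(N)$, the group of orientation preserving isometries, cover $N$. Closed
manifolds and homogeneous spaces are cocompact. For $f\in W^{1,p}(M;N)$ set
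$$\sigma_f(x):=\dist\big(df(x),SO(T_xM,T_{f(x)}N)\big),\qquad
e_p(f):=\|\sigma_f\|_{L^p(M)}.$$
Let $\cI$ be the set of maps with $\sigma_\phi=0$, that is, of orientation
preserving isometric immersions. The estimate in question is
\begin{equation}\label{eq:main}
\text{for every $f\in W^{1,p}(M;N)$ there is $\phi\in\cI$ with}\quad
d_{1,p}(f,\phi)\le C\,e_p(f).
\end{equation}
Here $C$ is independent of $f$, and $d_{1,p}$ is the intrinsic distance defined in
Section~\ref{se:sobolev}. If $N$ is closed and $\imath:N\to\R^d$ is an isometric
embedding, then $d_{1,p}(f,\phi)$ is comparable to the distance
$\|\imath\circ f-\imath\circ\phi\|_{W^{1,p}}$ used in \cite{CDM24}.

Let $\cK$ be the space of Killing fields on $M^\circ$, with no boundary condition.
We call $X\in\cK$ \emph{integrable} if for every $\phi\in\cI$ there is a family
$\phi_t\in\cI$, $|t|<\tau$, smooth in $(t,x)\in(-\tau,\tau)\times M^\circ$, with
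$$\phi_0=\phi,\qquad \partial_t\phi_t|_{t=0}=d\phi(X).$$
The term is borrowed from the theory of Jacobi fields \cite{AA81}.

\begin{theorem}\label{th:pairs}
Assume that $\cI\ne\emptyset$. The following are equivalent.
\begin{enumerate}
\item The estimate \eqref{eq:main} holds for every $p\in(1,\infty)$.
\item There are $\beta,C>0$ such that every smooth $f:M\to N$ with
$\|\sigma_f\|_{L^\infty}\le1$ satisfies
$\inf_{\phi\in\cI}\|d(f,\phi)\|_{L^1}\le C\|\sigma_f\|_{L^\infty}^\beta$.
\item Every $X\in\cK$ is integrable.
\end{enumerate}
\end{theorem}

Thus either the linear estimate holds for all $p$, or there is no power law even
between the weakest of the norms. Condition (iii) holds if all Killing fields are
tangent to $\partial M$ (Lemma~\ref{le:tangent}). In particular it holds if
$\cK=\{0\}$ or $\partial M=\emptyset$, so the theorem contains the one in
\cite{CDM24}.

The targets which are rigid for every $M$ have a geometric description. Let
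$\kappa(y)$ be the dimension of the space of germs of Killing fields at $y\in N$.
Two points lie in the same \emph{Killing orbit} if they can be joined by finitely
many integral curves of Killing fields defined on open subsets of $N$. The function
$\kappa$ is constant on each orbit.

\begin{theorem}\label{th:targets}
Let $1<p<\infty$. The following are equivalent.
\begin{enumerate}
\item The estimate \eqref{eq:main} holds for every $M$ with $\cI\ne\emptyset$.
\item It holds for every closed geodesic ball $M\subset N$ of radius less than the
injectivity radius.
\item The function $\kappa$ is constant on the closure of every Killing orbit.
\end{enumerate}
\end{theorem}

In the example of \cite{CDM26} the open flat disc is an orbit, and $\kappa$ drops
on its rim.

\begin{corollary}\label{co:KM}
Let $1<p<\infty$.
\begin{enumerate}
\item If $N$ is real analytic, for instance homogeneous or locally symmetric, then
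\eqref{eq:main} holds for every $M$ with $\cI\ne\emptyset$. If moreover $N$ is
simply connected and $M\subset N$, then $\phi$ extends to an element of
$\Isom_+(N)$.
\item On every closed manifold $N$ there is a residual set of smooth metrics for
which \eqref{eq:main} holds for every $M\subset N$, with $\phi$ the inclusion.
\end{enumerate}
\end{corollary}

This proves the conjectures of \cite{KM24} for generic metrics and for simply
connected symmetric spaces, including hyperbolic space. In other symmetric spaces
the estimate holds as well, but immersions may be needed: a small disc in a flat
torus can be rotated.

For maps of $M$ to itself no condition is required.

\begin{theorem}\label{th:self}
Let $M$ be as above and $1<p<\infty$. There is a constant $C$ such that for every
$f\in W^{1,p}(M;M)$ there is an orientation preserving isometry $\phi$ of $M$ onto
itself with $d_{1,p}(f,\phi)\le Ce_p(f)$.
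\end{theorem}

The last result concerns regularity. The quantity $e_p(f)$ makes sense for
continuous metrics. In that case $\cI$ denotes the set of Lipschitz maps with
$\sigma_\phi=0$ almost everywhere.

\begin{theorem}\label{th:rough}
Let $M$ and $N$ be closed, connected, oriented smooth $n$-manifolds with continuous
metrics $g$ and $h$. Assume that $\cI\ne\emptyset$ and let $1<p<\infty$. For every
$f\in W^{1,p}(M;N)$ there is $\phi\in\cI$ such that the following hold, with
constants independent of $f$.
\begin{enumerate}
\item $\|d(f,\phi)\|_{L^p}\le Ce_p(f)$.
\item If $h$ is H\"older continuous, then
$\|u\circ f-u\circ\phi\|_{W^{1,p}}\le C_u\,e_p(f)$ for every eigenfunction $u$ of
$\Delta_h$. Finitely many eigenfunctions form a $C^1$ embedding of $N$.
\item If $h$ is Lipschitz, then
$\|\imath\circ f-\imath\circ\phi\|_{W^{1,p}}\le C_\imath\,e_p(f)$ for every smooth
embedding $\imath:N\to\R^d$.
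\end{enumerate}
The estimate in (iii) fails for some $M=N$ whose metric is of class $C^{0,\alpha}$
for all $\alpha<1$.
\end{theorem}

We do not treat nonsmooth metrics in the presence of a boundary. All constants are
obtained by compactness and are not explicit.

\subsection{Strategy of proof}

As in \cite{FJM02,KMS19,CDM24}, we first reduce to uniformly Lipschitz maps which
are uniformly close to $\cI$. For smooth metrics there are then three steps.
\begin{enumerate}
\item Freezing the coefficients in the \emph{difference} $f-\phi$ and applying
Theorem~\ref{th:FJM} gives a nonlinear version of Korn's second inequality, valid
up to the boundary. This replaces the regularization by the heat flow in
\cite{CDM24} and by harmonic maps in \cite{CDM26}. Local estimates obtained by
freezing the metric also appear in \cite{Bas26}.
\item If \eqref{eq:main} fails, normalized differences converge to a nonzero
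Killing field. If this field is integrable, moving $\phi$ in its direction brings
$\phi$ closer to $f$. This follows the idea of minimizing over isometries in
\cite[Section 6]{CDM24}.
\item Conversely, every Killing field generates deformations whose strain vanishes
to infinite order. A H\"older estimate then forces a certain vector field on the
frame bundle of $N$ to be tangent to $\cI$. By Nagumo's invariance argument
\cite{Nag42} its flow preserves $\cI$.
\end{enumerate}

For continuous metrics the strain cannot be linearized, and we use a different
method. The Piola identity, whose Riemannian role was recognized in \cite{KMS19},
shows that $f$ pulls back eigenfunctions to eigenfunctions up to an error of order
$e_p(f)$. Hence $f$ is close to a \emph{linear} map in a spectral embedding of the
type introduced in \cite{BBG94}. This linear map almost preserves finitely many
moments of the volume measure, and the stabilizer of these moments consists of
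isometries. The estimate thus reduces to the fact that orbits of linear group
actions are immersed submanifolds.

\section{Preliminaries and notation}

We may assume that $M$ lies in a closed manifold $\hat M$. In Theorem~\ref{th:self}
we take $N=\hat M$ and consider maps with values in $M$. We write $d$ for inner
distances, $|Z|$ for volume, $\Det$ for the determinant in oriented orthonormal
bases, and $\cM$ for the Hardy--Littlewood maximal operator. The letter $D$ denotes
derivatives in coordinates.

\subsection{Sobolev maps and their distance}\label{se:sobolev}

Fix a proper isometric embedding $\imath:N\to\R^d$, see \cite{Mul09}. For
continuous metrics take any smooth embedding. A map $f$ belongs to $W^{1,p}(M;N)$
if $\imath\circ f\in W^{1,p}(M;\R^d)$. For each $y\in N$ the function $d(f,y)$ is
then in $W^{1,p}(M)$, with gradient bounded by $|df|$. The pointwise inequality for
scalar Sobolev functions \cite[Chapter 8]{HKST}, applied for a countable dense set
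of points $y$, gives
\begin{equation}\label{eq:pointwise}
d(f(x),f(x'))\le C\,d(x,x')\big(\cM|df|(x)+\cM|df|(x')\big)
\end{equation}
for $x,x'$ outside a null set.

Let the metrics be smooth. For linear maps $A:T_xM\to T_yN$ and $B:T_xM\to T_{y'}N$
set
$$\mathsf d(A,B):=\inf_\gamma\big(\mathrm{length}(\gamma)+|P_\gamma A-B|\big),\qquad
d_{1,p}(f,f'):=\|\mathsf d(df,df')\|_{L^p(M)}.$$
Here $\gamma$ runs over the paths from $y$ to $y'$ and $P_\gamma$ is parallel
transport. The distance $\mathsf d$ is invariant under $\Isom_+(N)$ and satisfies
$d(y,y')\le\mathsf d(A,B)\le d(y,y')+|A|+|B|$. If $y,y'$ range in a compact set and
$B$ is bounded, then $|d\imath\,P_\gamma^{-1}B-d\imath\,B|\le
C\,\mathrm{length}(\gamma)$. Hence in this case
\begin{equation}\label{eq:comparison}
C^{-1}\mathsf d(A,B)\le|\imath(y)-\imath(y')|+|d\imath\,A-d\imath\,B|
\le C\,\mathsf d(A,B).
\end{equation}

\subsection{Isometric immersions and Killing fields}\label{se:killing}

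Let the metrics be smooth. Each $\phi\in\cI$ is smooth in $M^\circ$
\cite[Theorem 1]{KMS19} and satisfies $\nabla d\phi=0$. It is therefore determined
by its differential at one point. In charts the equation expresses $D^2\phi$
through $\phi$ and $D\phi$, so all derivatives are bounded up to the boundary.
Consequently the set of $\phi\in\cI$ whose image meets a given compact set is
compact in $C^\infty(M;N)$.

For a $W^{1,p}$ solution of the Killing equation $\nabla X+(\nabla X)^T=0$, the
derivative $\nabla^2X$ is a contraction of the curvature tensor with $X$. Thus $X$
is smooth, all its derivatives are bounded on $M^\circ$, and $X=0$ if it vanishes
on an open set. Since $\partial M$ is Lipschitz, elements of $\cI$ and of $\cK$
extend smoothly to a neighbourhood of $M$ in $\hat M$. The extensions need not be
isometric or Killing.

Every $y\in N$ has a connected open neighbourhood $O_y$ on which all germs of
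Killing fields at $y$ are defined. Restriction to the germs at $y'\in O_y$ is
injective. Therefore
\begin{equation}\label{eq:germs}
\text{if $y'\in O_y$ and $\kappa(y')=\kappa(y)$, every Killing germ at $y'$ extends
to $O_y$.}
\end{equation}

\section{Lipschitz approximation and compactness}

The two results of this section are variants of results in \cite{KMS19}. The proofs
apply to the settings of all our theorems, including that of continuous metrics.

\begin{proposition}\label{pr:lip}
There are $\Lambda,C>0$ with the following property. For every $f\in W^{1,p}(M;N)$
there are a $\Lambda$-Lipschitz map $\tilde f:M\to N$ and a set $Z\subset M$ such
that $f=\tilde f$ and $df=d\tilde f$ almost everywhere outside $Z$, and
\begin{equation}\label{eq:lip}
\int_Z\big(1+d(f,\tilde f)+|df|+|d\tilde f|\big)^p\,d\vol\le Ce_p(f)^p.
\end{equation}
If $N=\hat M$ and $f$ takes values in $M$, then so does $\tilde f$.
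\end{proposition}

\begin{proof}
Let $\eps_0>0$ be small. If $e_p(f)\ge\eps_0$, take $Z=M$ and
$\tilde f\equiv f(x')$, where $x'$ is admissible in \eqref{eq:pointwise} and
$\cM|df|(x')\le C\|\cM|df|\|_{L^p}$.

Otherwise let $Z$ be the union of $\{\cM\sigma_f>1\}$ and the null set in
\eqref{eq:pointwise}. Then $|Z|\le Ce_p(f)^p$. Since $|df|\le\sqrt n+\sigma_f$, the
map $f$ is $C$-Lipschitz on $M\setminus Z$. After composing with an isometry, we
may assume that $f(M\setminus Z)$ lies in a fixed compact set $K$. Extend
$\imath\circ f$ from $M\setminus Z$ to a $C$-Lipschitz map $F:M\to\R^d$.

Every point of $M$ is within distance $C\eps_0^{p/n}$ of $M\setminus Z$. Hence $F$
takes values in a small neighbourhood of $\imath(K)$, and we define $\tilde f$ by
projecting $F$ to $\imath(N)$. For maps into $M$ we use instead a Lipschitz
retraction of a neighbourhood of $\imath(M)$ onto $\imath(M)$, which exists because
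$\partial M$ is Lipschitz. By \eqref{eq:pointwise}, the integrand in \eqref{eq:lip}
is at most $C(\cM\sigma_f)^p$ almost everywhere in $Z$. The maximal theorem
concludes the proof.
\end{proof}

By \eqref{eq:lip}, both $e_p(\tilde f)$ and each of the distances between $f$ and
$\tilde f$ that occur in our theorems are at most $Ce_p(f)$. It therefore suffices
to prove the rigidity estimates for $\Lambda$-Lipschitz maps.

\begin{proposition}\label{pr:compact}
Let $f_k$ be $\Lambda$-Lipschitz maps with values in a compact set and
$e_p(f_k)\to0$. Then a subsequence converges to some $\phi\in\cI$, uniformly and in
$W^{1,q}$ for all $q<\infty$.
\end{proposition}

\begin{proof}
A subsequence converges uniformly and weakly-$*$ in $W^{1,\infty}$ to a map $\phi$.
We have $\Det df_k\to1$ and $|df_k|\to\sqrt n$ in measure. Weak continuity of
Jacobians and convexity give $\Det d\phi=1$ and $|d\phi|\le\sqrt n$. By the
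arithmetic-geometric mean inequality for the singular values, $\sigma_\phi=0$. The
$L^2$ norms of the differentials converge, so the convergence is strong.
\end{proof}

\section{A nonlinear Korn inequality and linearization}

In Sections 4--6 the metrics are smooth. In this section we assume that
\begin{equation}\label{eq:sequence}
\begin{gathered}
\phi_k\in\cI,\qquad \phi_k\to\phi\ \text{ in }C^1(M;N),\\
f_k\text{ is $\Lambda$-Lipschitz},\qquad f_k\to\phi\ \text{ uniformly},
\end{gathered}
\end{equation}
and we set $\eta_k:=\|\imath\circ f_k-\imath\circ\phi_k\|_{L^p(M)}$.

\begin{proposition}\label{pr:korn}
There is $C$ such that, for all large $k$,
$$\|\imath\circ f_k-\imath\circ\phi_k\|_{W^{1,p}(M)}\le C\big(e_p(f_k)+\eta_k\big).$$
\end{proposition}

\begin{proof}
By compactness it suffices to prove the estimate in a relative neighbourhood of
each $x_0\in M$. Take oriented charts around $x_0=0$ and $\phi(x_0)$. If
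$x_0\in M^\circ$, let $U_r=(-r,r)^n$. If $x_0\in\partial M$, choose the chart so
that $M$ is the subgraph of a Lipschitz function $\gamma$, and let
$$U_r=\{x'\in(-r,r)^{n-1},\ \gamma(x')-r<x_n<\gamma(x')\}.$$
The sets $r^{-1}U_r$ are uniformly bilipschitz images of a cube.

In coordinates put $a=g^{-1/2}$, $b=h^{1/2}$ and $w=f_k-\phi_k$. Then
$\sigma_{f_k}=\dist(b(f_k)Df_k\,a,SO(n))$ and
$Q_k:=b(\phi_k)D\phi_k\,a\in SO(n)$. Since $b$ is Lipschitz and $Df_k$ is bounded,
$$Q_k^{-1}b(f_k)Df_k\,a=\Id+B_k\,Dw\,a+O(|w|),\qquad B_k:=(D\phi_k\,a)^{-1}.$$
Let $a_0=a(0)$ and $B=(D\phi(0)a_0)^{-1}$. Given $\omega>0$, for small $r$ and
large $k$ we have $|B_k-B|+|a-a_0|\le\omega$ in $U_r$. Hence
$$\dist(\Id+B\,Dw\,a_0,SO(n))\le\sigma_{f_k}+C|w|+C\omega|Dw|\quad\text{in }U_r.$$
Apply Theorem~\ref{th:FJM} to $v(z)=z+Bw(a_0z)$ on $a_0^{-1}U_r$. We obtain a
constant matrix $S$ with
$$\|Dw-S\|_{L^p(U_r)}\le C\big(e_p(f_k)+\eta_k+\omega\|Dw\|_{L^p(U_r)}\big),$$
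where $C$ is independent of $r$, $\omega$ and $k$.

Choose $\zeta\in C_c^\infty(U_r)$ with $\int\zeta=1$ and $0\le\zeta\le Cr^{-n}$.
Then $S=\int\zeta(S-Dw)-\int w\otimes D\zeta$, and so
$|U_r|^{1/p}|S|\le C\|Dw-S\|_{L^p(U_r)}+C_r\eta_k$. Altogether
$$\|Dw\|_{L^p(U_r)}\le C\omega\|Dw\|_{L^p(U_r)}+C_r\big(e_p(f_k)+\eta_k\big).$$
We fix $\omega$ with $C\omega\le\frac12$ and absorb the first term on the right.
\end{proof}

\begin{proposition}\label{pr:linear}
Assume in addition that $d_{1,p}(f_k,\phi_k)>k\,e_p(f_k)$. Then $\eta_k>0$ for
large $k$, and there is $X\in\cK\setminus\{0\}$ such that, along a subsequence,
$$W_k:=\eta_k^{-1}(\imath\circ f_k-\imath\circ\phi_k)\to d(\imath\circ\phi)(X)$$
weakly in $W^{1,p}(M)$ and strongly in $L^p(M)$.
\end{proposition}

\begin{proof}
Proposition~\ref{pr:korn} and \eqref{eq:comparison} give
$ke_p(f_k)<C(e_p(f_k)+\eta_k)$. Thus $\eta_k>0$, $e_p(f_k)/\eta_k\to0$, and $W_k$
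is bounded in $W^{1,p}$. A subsequence converges in the stated sense to some $W$
with $\|W\|_{L^p}=1$. The component of $W_k$ normal to $\imath(N)$ at
$\imath\circ\phi_k$ is at most $Cd(f_k,\phi_k)|W_k|$. Hence
$W=d(\imath\circ\phi)(X)$ for a nonzero $W^{1,p}$ vector field $X$.

The symmetric part of the bilinear form
$\langle d(\imath\circ f_k)+d(\imath\circ\phi_k),dW_k\rangle$ equals
$\eta_k^{-1}(f_k^*h-g)$. This tends to zero in $L^p$, because
$|f_k^*h-g|\le C\sigma_{f_k}$. By Proposition~\ref{pr:compact} the first factor
converges to $2d(\imath\circ\phi)$ in $L^{p'}$. Therefore the form
$$(v,v')\mapsto\langle d(\imath\circ\phi)v,dW\,v'\rangle=g(v,\nabla_{v'}X)$$
is skew-symmetric, which means that $X\in\cK$.
\end{proof}

\section{Flows on the set of isometric immersions}

Fix $X\in\cK$ and let $\theta_t$ be its local flow in $M^\circ$. For $x\in M^\circ$
the manifold
$$P_x:=\bigcup_{y\in N}SO(T_xM,T_yN)$$
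is a copy of the oriented orthonormal frame bundle of $N$. We give it a Riemannian
metric invariant under $\Isom_+(N)$. Let $V_x$ be the vector field on $P_x$ whose
integral curves $A(t)$, with base points $c(t)\in N$, solve
\begin{equation}\label{eq:V}
c'=A\,X(x),\qquad \tfrac{D}{dt}A=A\circ\nabla X(x).
\end{equation}
It is well defined because $\nabla X(x)$ is skew-symmetric. It is invariant under
$\Isom_+(N)$. By cocompactness its flow $\Fl_t$ exists for all times and has
Lipschitz constant at most $e^{L|t|}$ for some $L$.

Let $\psi_t$ be a smooth family of orientation preserving local isometries from a
neighbourhood of $x$ to $N$. Commuting derivatives and using $\nabla d\psi_t=0$, we
see that at each fixed time
\begin{equation}\label{eq:jet}
\partial_t\psi_t=d\psi_t(X)\ \text{ near }x\quad\Longrightarrow\quad
\tfrac{d}{dt}\,d\psi_t(x)=V_x(d\psi_t(x)).
\end{equation}
In particular $d(\phi\circ\theta_t)(x)=\Fl_t(d\phi(x))$ for $\phi\in\cI$, as long
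as $\theta_t(x)$ is defined.

Fix $x_0\in M^\circ$. By Section~\ref{se:killing}, the map $\phi\mapsto d\phi(x_0)$
is a bijection of $\cI$ onto a closed set $S\subset P_{x_0}$.

\begin{lemma}\label{le:flow}
The following are equivalent.
\begin{enumerate}
\item The field $X$ is integrable.
\item For each $\phi\in\cI$ we have $\dist(d(\phi\circ\theta_t)(x_0),S)=o(|t|)$ as
$t\to0$.
\item There is a one-parameter group of maps $T_t:\cI\to\cI$ with the following
property. For every connected open set $U\Subset M^\circ$ containing $x_0$ there is
$\tau>0$ such that $T_t\phi=\phi\circ\theta_t$ on $U$ for all $|t|<\tau$ and all
$\phi\in\cI$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (i). By \eqref{eq:jet}, the curve $d\phi_t(x_0)$ in $S$ has the same initial
velocity as $d(\phi\circ\theta_t)(x_0)$. This gives (ii).

Assume (ii). Let $A\in S$ and $\rho(t):=\dist(\Fl_tA,S)$. If $A'\in S$ is a point
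nearest to $\Fl_tA$, then
$$\rho(t+s)\le\dist(\Fl_s\Fl_tA,\Fl_sA')+\dist(\Fl_sA',S)
\le e^{L|s|}\rho(t)+o(|s|).$$
Since $\rho$ is continuous and $\rho(0)=0$, Gronwall's lemma for Dini derivatives
gives $\rho\equiv0$. Thus $S$ is invariant under $\Fl_t$. Define $T_t\phi\in\cI$ by
$d(T_t\phi)(x_0)=\Fl_t(d\phi(x_0))$. Choose $\tau$ so that $\theta_t$ is defined on
$U$ for $|t|<\tau$. Then $T_t\phi$ and $\phi\circ\theta_t$ are isometric immersions
of $U$ with the same differential at $x_0$, and (iii) follows.

Assume (iii). Since $T_{t+s}\phi=(T_t\phi)\circ\theta_s$ on $U$ for small $s$, the
family $\phi_t=T_t\phi$ is smooth and has initial velocity $d\phi(X)$.
\end{proof}

\begin{lemma}\label{le:tangent}
Let $\nu$ be the outer normal of $\partial M$. If $g(X,\nu)=0$ almost everywhere,
then $X$ generates a one-parameter group of isometries of $M$ onto itself. In
particular $X$ is integrable.
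\end{lemma}

\begin{proof}
Let $\hat\theta_t$ be the flow of a smooth extension of $X$ to $\hat M$. Since
$\Div X=0$ in $M$, every $\zeta\in C^\infty(\hat M)$ satisfies
$$\frac d{dt}\int_M\zeta\circ\hat\theta_t\,d\vol
=\int_M\Div\big((\zeta\circ\hat\theta_t)X\big)\,d\vol=0.$$
So $\hat\theta_t$ preserves the measure $\vol|_M$, and hence its support $M$. It
acts on $M$ by isometries, and we can take $\phi_t=\phi\circ\hat\theta_t$.
\end{proof}

\section{Proof of the main results for smooth metrics}

\begin{proof}[Proof of Theorem~\ref{th:pairs}]
Clearly (i) implies (ii) with $\beta=1$.

\medskip
{\it Step 1}: (iii) implies (i).\\
If \eqref{eq:main} fails, there are $\Lambda$-Lipschitz maps $f_k$ with
\begin{equation}\label{eq:contra}
d_{1,p}(f_k,\psi)>k\,e_p(f_k)\quad\text{for all }\psi\in\cI.
\end{equation}
After composing with isometries of $N$, all $f_k$ take values in one compact set.
The left side of \eqref{eq:contra} is then bounded for fixed $\psi$, so
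$e_p(f_k)\to0$. By Proposition~\ref{pr:compact} we may assume that
$f_k\to\phi\in\cI$ uniformly.

Fix a ball $B\Subset M^\circ$ around $x_0$. Let $\phi_k$ minimize
$\|\imath\circ f_k-\imath\circ\psi\|_{L^p(B)}$ among $\psi\in\cI$. The minimum
exists by Section~\ref{se:killing}, and it tends to zero. Every limit point of
$\phi_k$ agrees with $\phi$ on $B$, and hence on $M$. Thus \eqref{eq:sequence}
holds.

Let $X\ne0$ be the field from Proposition~\ref{pr:linear}. Using
Lemma~\ref{le:flow}, set $\psi_k:=T_{\eta_k}\phi_k\in\cI$. For large $k$ we have
$\psi_k=\phi_k\circ\theta_{\eta_k}$ on $B$. Hence
$\eta_k^{-1}(\imath\circ\psi_k-\imath\circ\phi_k)\to d(\imath\circ\phi)(X)$
uniformly on $B$. It follows that
$$\frac{\|\imath\circ f_k-\imath\circ\psi_k\|_{L^p(B)}}{\eta_k}\to0,\qquad
\frac{\|\imath\circ f_k-\imath\circ\phi_k\|_{L^p(B)}}{\eta_k}\to\|X\|_{L^p(B)}>0.$$
This contradicts the choice of $\phi_k$.

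\medskip
{\it Step 2}: (ii) implies (iii).\\
Let $\phi\in\cI$ and $X\in\cK$. Take smooth extensions $\hat\phi$ and $\hat X$, let
$\hat\theta_t$ be the flow of $\hat X$, and set
$f_t:=\hat\phi\circ\hat\theta_t|_M$ for small $t$. Fix $m$ with $m\beta>n+2$. The
smooth tensors $\hat\phi^*h-g$ and $\mathcal L_{\hat X}g$ vanish in $M^\circ$, so
they are $O(\dist(\cdot,M)^m)$. Therefore, uniformly on $M$,
$$f_t^*h-g=\hat\theta_t^*(\hat\phi^*h-g)
+\int_0^t\hat\theta_s^*\mathcal L_{\hat X}g\,ds=O(|t|^m).$$
Since $\Det df_t>0$, we get $\|\sigma_{f_t}\|_{L^\infty}\le C|t|^m$.

By (ii) there are $\psi_t\in\cI$ such that
$F_t:=\imath\circ f_t-\imath\circ\psi_t$ satisfies
$\|F_t\|_{L^1}\le C|t|^{m\beta}$. The maps $F_t$ are bounded in $C^2$, so
interpolation gives
$$|F_t(x_0)|+|dF_t(x_0)|\le C\|F_t\|_{L^1}^{1/(n+2)}=o(|t|).$$
Near $x_0$ we have $f_t=\phi\circ\theta_t$. Thus condition (ii) of
Lemma~\ref{le:flow} holds, and $X$ is integrable.
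\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:targets}]
Clearly (i) implies (ii).

\medskip
{\it Step 1}: (ii) implies (iii).\\
Let $y\in N$ and let $M\subset O_y$ be a small closed ball centred at $x_0=y$. The
estimate \eqref{eq:main} for one $p$ implies condition (ii) of
Theorem~\ref{th:pairs}. Hence all Killing fields of $M$ are integrable. The set
$E:=\{\psi(y):\psi\in\cI\}$ is closed and contains $y$. Moreover
$\kappa=\kappa(y)$ on $E$.

Let $c$ be an integral curve of a local Killing field $Y$, and suppose that
$c(t)=\psi(y)\in E$. The germ of $\psi^*Y$ at $y$ extends to some $X\in\cK$. By
Lemma~\ref{le:flow}, $c(t+s)=\psi(\theta_s(y))=(T_s\psi)(y)\in E$ for small $s$. So
$\{t:c(t)\in E\}$ is open and closed. It follows that $E$ contains the Killing
orbit of $y$, and hence its closure.

\medskip
{\it Step 2}: (iii) implies (i).\\
Let $\phi\in\cI$ and $X\in\cK$. For $x\in M^\circ$ let $A_t(x)$ be the integral
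curve of $V_x$ starting at $d\phi(x)$, and let $\phi_t(x)$ be its base point. The
family $\phi_t$ is smooth on $\R\times M^\circ$ and has initial velocity
$d\phi(X)$. By Theorem~\ref{th:pairs} it suffices to show that $d\phi_t=A_t$.

Fix $x$ and put $c(t)=\phi_t(x)$. Let $J$ be the set of times $t$ for which
$d\phi_t=A_t$ near $x$. Then $0\in J$. Let $t\in J$, and let $Y$ be a local Killing
field whose germ at $c(t)$ is $(\phi_t)_*X$. Denote its flow by $\chi_s$. We claim
that
\begin{equation}\label{eq:continue}
t+s\in J\ \text{ and }\ c(t+s)=\chi_s(c(t))\quad
\text{as long as $\chi_s(c(t))$ is defined.}
\end{equation}
Indeed, the maps $\psi_s=\chi_s\circ\phi_t$ are local isometries near $x$ with
$\partial_s\psi_s=d\psi_s(X)$. By \eqref{eq:jet}, $d\psi_s(x')=A_{t+s}(x')$ for
$x'$ near $x$. In particular $\psi_s=\phi_{t+s}$ near $x$, which proves
\eqref{eq:continue}. It follows that $J$ is open.

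Suppose now that $[0,T)\subset J$. By \eqref{eq:continue}, $c([0,T))$ lies in one
Killing orbit. Hence $\kappa(c(T))=\kappa(c(t))$ for $0\le t<T$, by (iii). For $t$
close to $T$, \eqref{eq:germs} shows that the germ $(\phi_t)_*X$ extends to a
Killing field $Y$ on $O_{c(T)}$. The integral curve of $Y$ through $c(t)$ has
constant speed $|X(x)|$. If $t$ is close enough to $T$, this curve stays in
$O_{c(T)}$ for a time longer than $T-t$. So $T\in J$ by \eqref{eq:continue}.
Negative times are treated in the same way, and $J=\R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:KM}]
(i): By Nomizu's theorem \cite{Nom60}, on a simply connected real analytic
Riemannian manifold every germ of a Killing field extends globally. Applying this
to small balls, we see that $\kappa$ is constant. So Theorem~\ref{th:targets}
applies. If $N$ is also simply connected, every isometry between connected open
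subsets of $N$ extends to a global isometry
\cite[Chapter VI, Corollary 6.4]{KN63}. We apply this to the restriction of $\phi$
to a small ball. The extension agrees with $\phi$ on $M$ by
Section~\ref{se:killing}.

(ii): By \cite[Proposition 1]{Sun85}, for a residual set of metrics no two disjoint
nonempty open subsets of $N$ are isometric. For such a metric every local isometry
is the identity. Hence $\kappa\equiv0$ and $\cI$ consists of the inclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:self}]
Let $G:=\{\phi\in\cI:\phi(M)\subset M\}$. Elements of $G$ map $M^\circ$ into
$M^\circ$, so $G$ is a compact semigroup. We first show that it is a group. Given
$\phi\in G$, choose $m_i\uparrow\infty$ with $\phi^{m_i}\to\psi$, and let $\chi$ be
a limit point of $\phi^{m_{i+1}-m_i-1}$. Then $\chi\circ\phi\circ\psi=\psi$. So
$\chi\circ\phi=\id$ on the open set $\psi(M^\circ)$, and hence on $M$. Since $\chi$
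commutes with $\phi$, it is the inverse of $\phi$.

Suppose that the theorem fails. As in Step 1 of the proof of
Theorem~\ref{th:pairs}, there are $\Lambda$-Lipschitz maps $f_k:M\to M$ which
satisfy \eqref{eq:contra} for all $\psi\in G$ and converge uniformly to some
$\phi\in G$. Let $\phi_k$ minimize $\|\imath\circ f_k-\imath\circ\psi\|_{L^p(M)}$
among $\psi\in G$. Then \eqref{eq:sequence} holds, and Proposition~\ref{pr:linear}
gives a field $X\ne0$.

The trace operator $W^{1,p}(M)\to L^p(\partial M)$ is compact. So along a
subsequence $W_k$ converges at almost every $x\in\partial M$. The maps
$\phi_k^{-1}$ are bounded in $C^2(M)$. In a chart around such a point we therefore
have
$$M\ni\phi_k^{-1}(f_k(x))=x+\eta_kX(x)+o(\eta_k).$$
This implies $g(X,\nu)(x)\le0$ if $\partial M$ is differentiable at $x$. Since
$\int_{\partial M}g(X,\nu)=\int_M\Div X=0$, we get $g(X,\nu)=0$ almost everywhere.

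By Lemma~\ref{le:tangent}, $\psi_k:=\phi_k\circ\hat\theta_{\eta_k}$ belongs to $G$.
It satisfies $\|\imath\circ f_k-\imath\circ\psi_k\|_{L^p(M)}=o(\eta_k)$, which
contradicts the choice of $\phi_k$.
\end{proof}

\section{Eigenfunctions and rigidity close to the identity}

From now on $M$ and $N$ are closed and the metrics are continuous. We recall some
linear theory \cite{GT,Mor66}. By the Calder\'on--Zygmund estimates and freezing of
coefficients, $1-\Delta_g:W^{1,s}(M)\to W^{-1,s}(M)$ is an isomorphism for all
$1<s<\infty$. Consequently eigenfunctions belong to every $W^{1,s}$, and
\begin{equation}\label{eq:fredholm}
\dist_{W^{1,s}}\big(U,\ker(\Delta_g+\lambda)\big)
\le C\|(\Delta_g+\lambda)U\|_{W^{-1,s}}.
\end{equation}
The span of the eigenfunctions is dense in $W^{1,s}$, and hence in $C^0$. Indeed,
if a functional $w$ annihilates it, then for large $j$ the function
$(1-\Delta_g)^{-j}w$ lies in $L^2$ and is orthogonal to all eigenfunctions.
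Eigenfunctions are $C^1$ if the metric is H\"older continuous. They lie in
$W^{2,s}$ for all $s<\infty$ if it is Lipschitz.

\subsection{Pull-back of eigenfunctions}

Fix $r\in(1,p)$ and $q\in(p,\infty)$ such that $W^{1,r}(M)\subset L^q(M)$. This is
possible if $r$ is close to $p$.

\begin{lemma}\label{le:pullback}
Let $-\Delta_hu=\lambda u$ on $N$. There is $C$ such that for every
$\Lambda$-Lipschitz map $f:M\to N$ with $e_p(f)\le1$ there is
$v\in\ker(\Delta_g+\lambda)$ with
$$\|u\circ f-v\|_{L^q}\le Ce_p(f).$$
If $h$ is H\"older continuous, the same holds with the $W^{1,p}$ norm in place of
the $L^q$ norm.
\end{lemma}

\begin{proof}
Let $\eps\in(0,1]$ with $e_p(f)\le\eps$. We prove the bounds with $\eps$ in place
of $e_p(f)$. This suffices, since the kernel is finite dimensional. Define $m$ by
$\frac1r=\frac1p+\frac1m$, and put $t=\eps^{-p/m}$.

\medskip
{\it Step 1}: Truncation in the target.\\
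The $(n-1)$-form $\omega={*du}$ lies in $L^s$ for all $s<\infty$, and
$d\omega=-\lambda u\,\vol_h$ is bounded. The Hodge decomposition for an auxiliary
smooth metric gives $\omega=d\beta+\omega_0$ with $\beta,\omega_0\in W^{1,s}$ for
all $s<\infty$. In particular $\omega_0$ is bounded.

Fix a large $s$. Apply Lipschitz truncation \cite[Section 6.6.3]{EG} at level $t$
to $u$ and to the coefficients of $\beta$. We obtain $u_t$, a form
$\omega_t=d\beta_t+\omega_0$, and a Borel set $Z\subset N$ with $|Z|\le Ct^{-s}$
such that
$$|u_t|+|du_t|+|\omega_t|\le Ct,\qquad d\omega_t=d\omega,\qquad
(u_t,du_t,\omega_t)=(u,du,\omega)\ \text{ outside }Z.$$
By H\"older's inequality on $Z$,
$\|u-u_t\|_{L^\infty}\le C\|u-u_t\|_{W^{1,n+1}}\le Ct^{1-s/(n+1)}$. For $s$ large,
depending only on $n,p,r$, we thus have
$$|Z|\le C\eps^p,\qquad\|u-u_t\|_{L^\infty}\le C\eps.$$

\medskip
{\it Step 2}: Pull-back.\\
The function $U=u_t\circ f$ satisfies $|dU|\le Ct$. Mollifying in charts, we find
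smooth forms $\omega^j$ with $|\omega^j|+|d\omega^j|\le Ct$ such that
$\omega^j\to\omega_t$ and $d\omega^j\to d\omega$ almost everywhere. Let $\alpha$ be
a weak-$*$ limit point of $f^*\omega^j$.

By the area formula, the preimage under $f$ of a null set meets $\{\Det df\ne0\}$
in a null set. Hence $\alpha=f^*\omega_t$ and $dU=f^*du_t$ almost everywhere on
$\{\Det df\ne0\}$. Passing to the limit in the Piola identity
$df^*\omega^j=f^*d\omega^j$ gives
$$|\alpha|\le Ct,\qquad d\alpha=-\lambda\,(u\circ f)\Det df\,\vol_g.$$
Therefore
\begin{equation}\label{eq:almost}
(\Delta_g+\lambda)U\,\vol_g=d({*dU}-\alpha)
+\lambda\big(U-(u\circ f)\Det df\big)\vol_g.
\end{equation}
Since $|1-\Det df|\le C\sigma_f$, the last term has $L^p$ norm at most $C\eps$.

\medskip
{\it Step 3}: The error term.\\
Choose $c>0$ such that $\Det df\ge\frac12$ on $G:=\{\sigma_f\le c\}$. Then
$|M\setminus G|\le C\eps^p$. For a bounded Borel function $F\ge0$ on $N$ we have
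$\int_M(F\circ f)\Det df=\deg f\int_NF$, and $|\deg f|\le C$. Hence
\begin{equation}\label{eq:degree}
\int_GF\circ f\le C\int_NF+C\eps^p\sup F.
\end{equation}
Taking $F=1_Z$, we see that $Y:=(M\setminus G)\cup f^{-1}(Z)$ satisfies
$|Y|\le C\eps^p$. Taking $F=|du_t|^m$ and using $t^m\eps^p=1$, we see that
$|du_t|\circ f$ is bounded in $L^m(G)$.

Pull-back by an element of $SO(T_xM,T_yN)$ commutes with the Hodge star. Outside
$Y$ we thus have
$$|{*dU}-\alpha|=|{*f^*du}-f^*({*du})|\le C\sigma_f\,|du_t|\circ f.$$
By H\"older's inequality,
$$\|{*dU}-\alpha\|_{L^r(M)}\le C\eps+Ct|Y|^{1/r}\le C\eps.$$
Now \eqref{eq:almost} and \eqref{eq:fredholm} give $v\in\ker(\Delta_g+\lambda)$
with $\|U-v\|_{W^{1,r}}\le C\eps$. This proves the first assertion.

If $h$ is H\"older continuous, then $u\in C^1$ and no truncation is needed. With
$U=u\circ f$ and $\alpha=f^*\omega$ we have $|{*dU}-\alpha|\le C\sigma_f$ almost
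everywhere. We conclude by using \eqref{eq:fredholm} with exponent $p$.
\end{proof}

\subsection{The spectral embedding}

Let $\Phi_\ell:M\to\R^{k_\ell}$ be the map whose components are $L^2$-orthonormal
bases of the first $\ell$ eigenspaces of $-\Delta_g$, listed in order. For a
continuous metric $\Phi_\ell$ need not be bilipschitz. The next lemma is a
substitute. Its proof renormalizes an almost harmonic map by a matrix at each
scale, a device which we take from \cite{CN15}.

\begin{lemma}\label{le:embedding}
Let $1<s<\infty$. For all large $\ell$ the map $\Phi_\ell$ is injective, and there
is $\Gamma\in L^s(M)$ with
\begin{equation}\label{eq:inverse}
d(x,y)\le\Gamma(x)\,|\Phi_\ell(x)-\Phi_\ell(y)|\quad\text{for all }x\ne y.
\end{equation}
If $g$ is H\"older continuous, $\Phi_\ell$ is a $C^1$ embedding for large $\ell$.
\end{lemma}

\begin{proof}
For $B\subset\R^n$ write $[w]_B=(|B|^{-1}\int_B|w|^{n+1})^{1/(n+1)}$. We denote the
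operator norm by $\|\cdot\|$.

\medskip
{\it Step 1}: Renormalization.\\
Let $0<\delta\le\eps$ be small constants, to be chosen below. Suppose that
$U:B_2\to\R^n$ solves $\Div(a\,DU)=F$ componentwise, where
\begin{equation}\label{eq:small}
|a-\Id|\le\delta,\qquad|F|\le\delta,\qquad
[DU-\Id]_{B(x,1)}\le\eps\ \text{ for all }x\in B_1.
\end{equation}
We claim that for each $x\in B_1$ and $\rho\le1$ there is an invertible matrix
$A=A(x,\rho)$ with
\begin{equation}\label{eq:renorm}
[A^{-1}DU-\Id]_{B(x,\rho)}\le C\eps,
\end{equation}
where $C$ depends only on $n$.

To see this, assume that $[DU-\Id]_{B}\le\eps$ and $\rho|F|\le\delta$ on a ball
$B=B(x,\rho)$. Let $H$ be the harmonic function with the boundary values of $U$ on
$B$. Then $[DU-DH]_B\le C\delta$. By interior estimates for $H$, the matrix
$A'=DH(x)$ satisfies $|A'-\Id|\le C\eps$ and
$$[DU-A']_{B(x,\vartheta\rho)}\le C\vartheta\eps+C\vartheta^{-1}\delta
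\quad\text{for }\vartheta\le\tfrac12.$$
Fix $\vartheta$ with $C\vartheta\le\frac14$. Take $\eps$ so small that
$\|A'^{-1}\|\le2$, and then $\delta$ with $C\vartheta^{-1}\delta\le\eps/4$. Now
$A'^{-1}U$ and $A'^{-1}F$ satisfy the same assumptions on $B(x,\vartheta\rho)$.
Iteration gives \eqref{eq:renorm} for $\rho=\vartheta^j$, and hence for all
$\rho\le1$.

\medskip
{\it Step 2}: Integrability of the inverse.\\
Let $x\ne y$ be points of $B_{1/2}$ and $A=A(x,|x-y|)$. Morrey's inequality and
\eqref{eq:renorm} give $|A^{-1}(U(y)-U(x))-(y-x)|\le C\eps|x-y|$. For small $\eps$
we obtain
\begin{equation}\label{eq:lower}
|x-y|\le2\|A^{-1}\|\,|U(x)-U(y)|.
\end{equation}
In particular $U$ is injective on $B_{1/2}$.

Let $Q_0\subset B_{1/2}$ be a cube centred at $0$, and set
$b=\log\|(DU)^{-1}\|$. Let $Q\subset Q_0$ be a cube or a ball, and let $A_Q$ be the
matrix associated with the circumscribed ball. By \eqref{eq:renorm} and Chebyshev's
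inequality, on at least three quarters of $Q$ the matrix $DU$ is invertible and
\begin{equation}\label{eq:osc}
\big|b-\log\|A_Q^{-1}\|\big|\le C\eps.
\end{equation}
By the Lebesgue density theorem, $b$ is finite almost everywhere in $Q_0$.

We now use the John--Str\"omberg theorem \cite{John65,Str79}. It states that if on
three quarters of each subcube $Q$ a function $b$ differs from a constant $c_Q$ by
at most $\tau$, then
$$|\{x\in Q_0:|b-c_{Q_0}|>\mu\}|\le Ce^{-c\mu/\tau}|Q_0|\quad\text{for all }\mu>0,$$
with $c,C$ depending only on $n$. Thus $\exp b\in L^s(Q_0)$ if $\eps$ is small in
terms of $s$ and $n$. By \eqref{eq:osc}, for $x,y$ near $0$ the factor $\|A^{-1}\|$
in \eqref{eq:lower} is at most $C\cM(1_{Q_0}\exp b)(x)$. This function of $x$
belongs to $L^s$.

\medskip
{\it Step 3}: Construction of $U$ from eigenfunctions.\\
Let $x_0\in M$. Take a chart centred at $x_0$ with $g(x_0)=\Id$, and rescale a
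small ball to $B_3$. Then $\Delta_g$ is a positive continuous multiple of
$\Div(a\,D\,\cdot)$, with $a$ as close to $\Id$ as we wish. Let $H$ solve
$\Delta_gH=0$ in $B_3$ with $H=\id$ on $\partial B_3$. It satisfies
$[DH-\Id]_{B_3}\le C\|a-\Id\|_{L^\infty}$. Choose $V\in W^{1,n+1}(M;\R^n)$ with
$V=H$ in $B_{5/2}$.

The distribution $w=(1-\Delta_g)V$ equals the continuous function $H$ in $B_{5/2}$.
By a cut-off and mollification, $w$ is the $W^{-1,n+1}$ limit of continuous
functions which equal $H$ in $B_2$. By density in $C^0$ there are therefore finite
sums of eigenfunctions $w_j$ with $w_j\to w$ in $W^{-1,n+1}$ and $w_j\to H$
uniformly in $B_2$.

The finite sums of eigenfunctions $U_j=(1-\Delta_g)^{-1}w_j$ converge to $V$ in
$W^{1,n+1}$, and hence uniformly. Moreover $\Delta_gU_j=U_j-w_j\to0$ uniformly in
$B_2$. So $U=U_j$ satisfies \eqref{eq:small} for large $j$. If $g$ is H\"older
continuous, the rescaling also makes the H\"older norm of $a-\Id$ small. Schauder
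estimates then show that $DU(0)$ is close to $\Id$.

Finally we cover $M$ by finitely many of the neighbourhoods from Step 2. For large
$\ell$ the corresponding maps $U$ are linear functions of $\Phi_\ell$. This proves
the assertions for pairs with $d(x,y)<r_0$, for some $r_0>0$. Eigenfunctions
separate points, so finitely many of them separate the compact set of pairs with
$d(x,y)\ge r_0$.
\end{proof}

\subsection{Reduction to a linear group action}

\begin{proposition}\label{pr:near}
There are $\eps,C>0$ with the following property. If $f:M\to M$ is
$\Lambda$-Lipschitz and $e_p(f)+\sup d(f,\id)\le\eps$, then there is a Lipschitz
map $\psi:M\to M$ with $\sigma_\psi=0$ and $\|d(f,\psi)\|_{L^p}\le Ce_p(f)$.
\end{proposition}

\begin{proof}
Define $s$ by $\frac1p=\frac1q+\frac1s$, and let Lemma~\ref{le:embedding} hold for
$\ell\ge\ell_0$. We use twice that a decreasing sequence of compact Lie groups is
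eventually constant.

\medskip
{\it Step 1}: Linear symmetries are isometries.\\
Let $\mathcal B_\ell$ be the group of invertible block diagonal matrices on
$\R^{k_\ell}$, with one block for each eigenspace. Set
$$\mu_\ell:=(\Phi_\ell)_\#\vol,\qquad
G_\ell:=\{A\in\mathcal B_\ell:A_\#\mu_\ell=\mu_\ell\}.$$
The matrix of second moments of $\mu_\ell$ is the identity. So $G_\ell$ is a closed
subgroup of $O(k_\ell)$. Let $\ell\ge\ell_0$. Each $A\in G_\ell$ preserves the
support $\Phi_\ell(M)$ of $\mu_\ell$. It therefore defines a volume preserving
homeomorphism $\psi_A$ of $M$ by
$$\Phi_\ell\circ\psi_A=A\Phi_\ell.$$
The map $\psi_A$ is determined by the first $\ell_0$ blocks of $A$. Restricting to
these blocks, we obtain a decreasing sequence of closed subgroups of $G_{\ell_0}$.
Fix $\ell$ from which on this sequence is constant, and write $\Phi=\Phi_\ell$.

Let $A\in G_\ell$ and $\psi=\psi_A$. By the choice of $\ell$, the unitary operator
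$v\mapsto v\circ\psi$ preserves \emph{every} eigenspace. Hence it preserves
$W^{1,2}(M)$ and the form $\mathcal E(v,w)=\int\langle dv,dw\rangle$. That such a
map is an isometry is a classical principle, compare \cite{ABE12}, and we include
the argument. For bounded $v,w\in W^{1,2}$ we have
$$\int w\,|dv|^2=\mathcal E(v,vw)-\tfrac12\mathcal E(v^2,w).$$
For smooth $v$ and $w$ it follows that
$$\int(w\circ\psi)\,|d(v\circ\psi)|^2=\int w\,|dv|^2
=\int(w\circ\psi)\,(|dv|^2\circ\psi).$$
Thus $|d(v\circ\psi)|=|dv|\circ\psi$ almost everywhere. So $\psi$ is Lipschitz and
$d\psi$ is orthogonal almost everywhere. If $A$ is close to $\Id$, then $\psi$ is
uniformly close to $\id$ and has degree one. In that case $\Det d\psi=1$ almost
everywhere, that is, $\sigma_\psi=0$.

\medskip
{\it Step 2}: Finitely many moments suffice.\\
For $A\in\mathcal B_\ell$ let $m_j(A)$ be the vector of the integrals
$\int_MP(A\Phi)\,d\vol$, where $P$ runs over the monomials of degree at most $j$.
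Then $m_j(A)=\varrho_j(A)\,m_j(\Id)$ for a linear representation $\varrho_j$ of
$\mathcal B_\ell$.

For $j\ge2$ the stabilizers of $m_j(\Id)$ form a decreasing sequence of closed
subgroups of $O(k_\ell)$. By the Weierstrass theorem their intersection is
$G_\ell$. We can therefore fix $j$ such that the stabilizer equals $G_\ell$. The
orbit map induces an immersion of $\mathcal B_\ell/G_\ell$, and so
\begin{equation}\label{eq:orbit}
\dist(A,G_\ell)\le C|m_j(A)-m_j(\Id)|\quad\text{for $A$ close to $\Id$}.
\end{equation}

\medskip
{\it Step 3}: Conclusion.\\
Applying Lemma~\ref{le:pullback} to the components of $\Phi$, we find a block
diagonal matrix $A$ with
$$\|\Phi\circ f-A\Phi\|_{L^q}\le Ce_p(f).$$
If $\eps$ is small, then $A$ is close to $\Id$ and $\deg f=1$. For each monomial
$P$ of degree at most $j$ we get
$$\int P(A\Phi)=\int P(\Phi\circ f)\Det df+O(e_p(f))=\int P(\Phi)+O(e_p(f)).$$
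By \eqref{eq:orbit} there is $A'\in G_\ell$ with $|A-A'|\le Ce_p(f)$. The map
$\psi=\psi_{A'}$ satisfies $\sigma_\psi=0$ and
$\|\Phi\circ f-\Phi\circ\psi\|_{L^q}\le Ce_p(f)$. Since $\psi$ preserves volume,
\eqref{eq:inverse} and H\"older's inequality give
$$\|d(f,\psi)\|_{L^p}\le\|\Gamma\circ\psi\|_{L^s}\,
\|\Phi\circ f-\Phi\circ\psi\|_{L^q}\le Ce_p(f).\qedhere$$
\end{proof}

\section{Proof of the main result for continuous metrics}

\begin{proof}[Proof of Theorem~\ref{th:rough}]
By Proposition~\ref{pr:lip} we may assume that $f$ is $\Lambda$-Lipschitz. The
embedding statement in (ii) is part of Lemma~\ref{le:embedding}.

\medskip
{\it Step 1}: Each $\phi\in\cI$ is a covering map.\\
Let $x_0\in M$, and take oriented charts with $g(x_0)=h(\phi(x_0))=\Id$. Given
$\eps>0$, we have $\dist(D\phi,SO(n))\le\eps$ near $x_0$. For $x,y$ near $x_0$
apply Theorem~\ref{th:FJM} with exponent $n+1$ on $B(x,2|x-y|)$. Morrey's
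inequality gives $|\phi(x)-\phi(y)-R(x-y)|\le C\eps|x-y|$ for some $R\in SO(n)$.
Thus $\phi$ is locally bilipschitz. By invariance of domain and compactness it is a
covering map. Its degree is $|M|/|N|$.

\medskip
{\it Step 2}: Proof of (i).\\
If (i) fails, there are $\Lambda$-Lipschitz maps $f_k$ with
$\|d(f_k,\psi)\|_{L^p}>ke_p(f_k)$ for all $\psi\in\cI$. Then $e_p(f_k)\to0$. By
Proposition~\ref{pr:compact} we may assume that $f_k\to\phi\in\cI$ uniformly.

Give $M$ the smooth structure for which $\phi$ is a local diffeomorphism, and the
continuous metric $\phi^*h$. By Step 1 the identity map from the old manifold to
the new one is bilipschitz, and its differential is an orientation preserving
isometry almost everywhere. So this change affects neither $\cI$ nor the quantities
in (i).

For large $k$ we can write $f_k=\phi\circ\tilde f_k$ with $\tilde f_k:M\to M$ and
$\tilde f_k\to\id$ uniformly. The maps $\tilde f_k$ are $\Lambda$-Lipschitz and
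satisfy $\sigma_{\tilde f_k}=\sigma_{f_k}$. Let $\psi_k$ be given by
Proposition~\ref{pr:near}. Then $\phi\circ\psi_k\in\cI$ and
$\|d(f_k,\phi\circ\psi_k)\|_{L^p}\le Ce_p(f_k)$, which is a contradiction.

\medskip
{\it Step 3}: Proof of (ii).\\
Let $\phi$ be as in (i). The estimate is trivial if $e_p(f)>1$. Otherwise
Lemma~\ref{le:pullback} gives $v\in\ker(\Delta_g+\lambda)$ with
$\|u\circ f-v\|_{W^{1,p}}\le Ce_p(f)$. Applied to $\phi$, it shows that
$u\circ\phi$ lies in the same finite dimensional space. Since $u$ is Lipschitz,
$$\|v-u\circ\phi\|_{W^{1,p}}\le C\|v-u\circ\phi\|_{L^p}
\le Ce_p(f)+C\|d(f,\phi)\|_{L^p}\le Ce_p(f).$$

\medskip
{\it Step 4}: Proof of (iii).\\
Let $\Psi$ be a $C^1$ embedding of $N$ by eigenfunctions. By (ii) and Sobolev's
inequality, $\|d(f,\phi)\|_{L^q}\le Ce_p(f)$. Define the matrix field
$L:=d\imath\,(d\Psi^Td\Psi)^{-1}d\Psi^T$ on $N$. It satisfies $L\,d\Psi=d\imath$.
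Since $h$ is Lipschitz, $L\in W^{1,s}$ for all $s<\infty$. Morrey's inequality
gives
$$|L(y)-L(y')|\le\Gamma'(y)\,d(y,y'),\qquad
\Gamma':=C\big(\cM|dL|^{n+1}\big)^{1/(n+1)},$$
and $\Gamma'\in L^s$ for all $s<\infty$. We have
$$d(\imath\circ f)-d(\imath\circ\phi)
=L(f)\big(d(\Psi\circ f)-d(\Psi\circ\phi)\big)
+\big(L(f)-L(\phi)\big)\,d(\Psi\circ\phi).$$
The first term is controlled by (ii). The second is at most
$C(\Gamma'\circ\phi)\,d(f,\phi)$. By Step 1, $\|\Gamma'\circ\phi\|_{L^s}$ does not
depend on $\phi$. Since $q>p$, H\"older's inequality gives (iii).

\medskip
{\it Step 5}: Failure of (iii) for H\"older metrics.\\
Let $b:\R\to(0,\infty)$ be $1$-periodic with mean one, nowhere differentiable, and
of class $C^{0,\alpha}$ for all $\alpha<1$. An affine function of the Takagi
function will do. Let $M=\R^n/\mathbb Z^n$ with the flat metric $g$, and consider
the $C^1$ diffeomorphism
$$\Theta(x)=\Big(\int_0^{x_1}b,\ x_2,\dots,x_n\Big).$$
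Let $N$ be the same torus with the metric $h=\Theta_*g$, which is $C^{0,\alpha}$
for all $\alpha<1$. Then $\cI=\Theta\circ\Isom_+(M)$. The maps
$$f_t(x)=\Theta(x_1+t\sin2\pi x_1,x_2,\dots,x_n)$$
satisfy $e_p(f_t)\le Ct$.

Suppose that the estimate in (iii) holds. For small $t>0$ the approximating map is
then $\Theta(\cdot+a^t)$ with $|a^t|\le Ct$. Comparing derivatives in the first
variable, we find
$$\|b(x_1+t\sin2\pi x_1)-b(x_1+a^t_1)\|_{L^p}\le Ct.$$
Divide by $t$ and pass to a subsequence with $a_1^t/t\to a$. In the limit
$(\sin2\pi x_1-a)\,b'\in L^p$ in the sense of distributions. So $b$ is absolutely
continuous on some interval, which is impossible. Composing on the right with the
bilipschitz isometry $\Theta^{-1}$ turns this into an example with $M=N$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AA81} W.~K. Allard and F.~J. Almgren, On the radial behavior of minimal
surfaces and the uniqueness of their tangent cones. \emph{Ann. of Math.} 113
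(1981), 215--265.
\bibitem{ABE12} W. Arendt, M. Biegert and A.~F.~M. ter Elst, Diffusion determines
the manifold. \emph{J. Reine Angew. Math.} 667 (2012), 1--25.
\bibitem{Bas26} M. Ba\c{s}tu\u{g}, Asymptotic rigidity of codimension-1 isometric
immersions via quantitative estimates. arXiv:2604.09387.
\bibitem{BBG94} P. B\'erard, G. Besson and S. Gallot, Embedding Riemannian
manifolds by their heat kernel. \emph{Geom. Funct. Anal.} 4 (1994), 373--398.
\bibitem{CN15} J. Cheeger and A. Naber, Regularity of Einstein manifolds and the
codimension 4 conjecture. \emph{Ann. of Math.} 182 (2015), 1093--1165.
\bibitem{CLS22} G.-Q.~G. Chen, S. Li and M. Slemrod, On asymptotic rigidity and
continuity problems in nonlinear elasticity on manifolds and hypersurfaces.
arXiv:2104.01499.
\bibitem{CDM24} S. Conti, G. Dolzmann and S. M\"uller, Optimal rigidity estimates
for maps of a compact Riemannian manifold to itself. arXiv:2402.06448.
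\bibitem{CDM26} S. Conti, G. Dolzmann and S. M\"uller, Uniform $W^{2,m}$
approximation of almost isometric maps. arXiv:2609.37249.
\bibitem{CS06} S. Conti and B. Schweizer, Rigidity and Gamma convergence for
solid-solid phase transitions with $SO(2)$ invariance. \emph{Comm. Pure Appl.
Math.} 59 (2006), 830--868.
\bibitem{CZ23} S. Conti and B. Zwicknagl, The tapering length of needles in
martensite/martensite macrotwins. \emph{Arch. Ration. Mech. Anal.} 247 (2023).
\bibitem{EG} L.~C. Evans and R.~F. Gariepy, \emph{Measure Theory and Fine
Properties of Functions}. CRC Press, 1992.
\bibitem{FJM02} G. Friesecke, R.~D. James and S. M\"uller, A theorem on geometric
rigidity and the derivation of nonlinear plate theory from three-dimensional
elasticity. \emph{Comm. Pure Appl. Math.} 55 (2002), 1461--1506.
\bibitem{FJM06} G. Friesecke, R.~D. James and S. M\"uller, A hierarchy of plate
models derived from nonlinear elasticity by Gamma-convergence. \emph{Arch. Ration.
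Mech. Anal.} 180 (2006), 183--236.
\bibitem{GT} D. Gilbarg and N.~S. Trudinger, \emph{Elliptic Partial Differential
Equations of Second Order}. Springer, 2001.
\bibitem{HKST} J. Heinonen, P. Koskela, N. Shanmugalingam and J.~T. Tyson,
\emph{Sobolev Spaces on Metric Measure Spaces}. Cambridge University Press, 2015.
\bibitem{John61} F. John, Rotation and strain. \emph{Comm. Pure Appl. Math.} 14
(1961), 391--413.
\bibitem{John65} F. John, Quasi-isometric mappings. In \emph{Seminari 1962/63 di
Analisi, Algebra, Geometria e Topologia}, vol.~2, Cremonese, 1965, 462--473.
\bibitem{KN63} S. Kobayashi and K. Nomizu, \emph{Foundations of Differential
Geometry}, vol.~I. Interscience, 1963.
\bibitem{KM24} R. Kupferman and C. Maor, Linearization in incompatible elasticity
for general ambient spaces. arXiv:2402.08041.
\bibitem{KMS19} R. Kupferman, C. Maor and A. Shachar, Reshetnyak rigidity for
Riemannian manifolds. \emph{Arch. Ration. Mech. Anal.} 231 (2019), 367--408.
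\bibitem{LN26} S. Li and I. Newell, A geometric rigidity estimate for codimension-1
immersions into spheres. arXiv:2609.37665.
\bibitem{Mor66} C.~B. Morrey, \emph{Multiple Integrals in the Calculus of
Variations}. Springer, 1966.
\bibitem{Mul09} O. M\"uller, A note on closed isometric embeddings. \emph{J. Math.
Anal. Appl.} 349 (2009), 297--298.
\bibitem{Nag42} M. Nagumo, \"Uber die Lage der Integralkurven gew\"ohnlicher
Differentialgleichungen. \emph{Proc. Phys.-Math. Soc. Japan} 24 (1942), 551--559.
\bibitem{Nom60} K. Nomizu, On local and global existence of Killing vector fields.
\emph{Ann. of Math.} 72 (1960), 105--120.
\bibitem{Res67} Yu.~G. Reshetnyak, Liouville's theorem on conformal mappings for
minimal regularity assumptions. \emph{Siberian Math. J.} 8 (1967), 631--634.
\bibitem{Str79} J.-O. Str\"omberg, Bounded mean oscillation with Orlicz norms and
duality of Hardy spaces. \emph{Indiana Univ. Math. J.} 28 (1979), 511--544.
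\bibitem{Sun85} T. Sunada, Riemannian coverings and isospectral manifolds.
\emph{Ann. of Math.} 121 (1985), 169--186.
\end{thebibliography}
\end{document}
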